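\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[CRITICAL RESTRICTION ESTIMATES WITHOUT CONJUGATE POINTS]{THE FULL LOGARITHMIC GAIN IN CRITICAL EIGENFUNCTION RESTRICTION ESTIMATES IN THE ABSENCE OF CONJUGATE POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact surface without conjugate points, we bound the $L^4$ norm of a normalized eigenfunction over a unit geodesic segment by $C\lambda^{1/4}(\log\lambda)^{-1/2}$. For nonpositive curvature, Xi and Zhang had obtained the gain $(\log\log\lambda)^{-1/8}$, and Blair the gain $(\log\lambda)^{-1/4}$. Our proof only requires that the geodesics meeting the given one have no conjugate points, and under this hypothesis the bound is attained by exact eigenfunctions. We also find the sharp bound for spectral windows of every width at most one. The main step is to follow the nearly tangential waves for a time adapted to the geodesic, which can be as long as $(\log\lambda)^2$. An additional orthogonality argument gives the gain $(\log\lambda)^{-1/2}$ for the critical $L^2$ estimate in dimension three, and the gain then holds for all dimensions and exponents.
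\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge2$. Put $P=\sqrt{-\Delta_g}$, let $\chi_I$ be the spectral projection of $P$ onto an interval $I$, and let $e_\lambda$ denote a solution of
\[-\Delta_ge_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1.\]

The concentration of $e_\lambda$ can be measured by restricting it to geodesics. By Burq, G\'erard and Tzvetkov \cite{burq}, Hu \cite{hu}, and Chen and Sogge \cite{chensogge} for $(n,p)=(3,2)$, we have
\begin{equation}\label{rest}
\|\chi_{[\lambda,\lambda+1]}\|_{L^2(M)\to L^p(\gamma)}\le C(1+\lambda)^{\sigma(n,p)},\qquad 2\le p\le\infty,
\end{equation}
uniformly over the set $\it\Pi$ of unit geodesic segments $\gamma$. Here
\[\sigma(2,p)=\max\Big\{\frac14,\frac12-\frac1p\Big\},\qquad \sigma(n,p)=\frac{n-1}2-\frac1p\quad(n\ge3).\]
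The pairs $(n,p)=(2,4)$ and $(3,2)$ are critical: for them, concentration at a point and concentration along $\gamma$ both saturate \eqref{rest}.

Suppose that the curvature is nonpositive. B\'erard's work \cite{berard} then gives
\begin{equation}\label{berard}
\|e_\lambda\|_{L^\infty(M)}\le C\lambda^{\frac{n-1}2}(\log\lambda)^{-\frac12},
\end{equation}
and this remains true without conjugate points \cite{berard,bon}. Chen \cite{chen} obtained the same gain for geodesic restrictions above the critical exponent. On surfaces, qualitative gains for $p<4$ and $p=4$ were found in \cite{sz} and \cite{chensogge}, and Blair and Sogge \cite{top} gained $(\log\lambda)^{-1/4}$ for $p=2$. The first quantitative result for $p=4$ is due to Xi and Zhang \cite{xz}, who gained $(\log\log\lambda)^{-1/8}$ in general and a power of $\log\lambda$ on hyperbolic surfaces. Blair \cite{blair} then proved
\begin{equation}\label{blair}
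\|\chi_{[\lambda,\lambda+(\log\lambda)^{-1}]}\|_{L^2(M)\to L^4(\gamma)}\le C\lambda^{\frac14}(\log\lambda)^{-\frac14}
\end{equation}
on all nonpositively curved surfaces. To our knowledge this has remained the best bound for eigenfunctions in that class. Sogge observed that strictly negative curvature gives $(\log\lambda)^{-1/2}$; see \cite[Remark 1]{zhang}. For the related $L^p(M)$ problem, the sharp bounds for windows of width $(\log\lambda)^{-1}$ were obtained by Huang and Sogge \cite{hs}, and extended to manifolds without conjugate points by Zhang \cite{zhang26}.

Estimate \eqref{blair} is sharp on flat tori, so further progress requires shorter windows. We treat all window widths, and we assume nothing about the sign of the curvature. Call a complete geodesic \emph{admissible} if no geodesic that meets it, including itself, contains a pair of conjugate points. Let $\it\Pi_0$ be the set of unit segments of admissible geodesics. If $M$ has no conjugate points, then $\it\Pi_0=\it\Pi$.

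\begin{theorem}\label{thm1}
Let $n=2$. There is $C=C(M,g)$ such that for $\gamma\in\it\Pi_0$, $\lambda\ge2$ and $0\le\delta\le1$,
\begin{equation}\label{main}
\|\chi_{[\lambda,\lambda+\delta]}\|_{L^2(M)\to L^4(\gamma)}\le C\lambda^{\frac14}\big(\delta^{\frac14}+(\log\lambda)^{-\frac12}\big).
\end{equation}
In particular, if $M$ has nonpositive curvature, or merely no conjugate points, then
\begin{equation}\label{maineig}
\sup_{\gamma\in\it\Pi}\|e_\lambda\|_{L^4(\gamma)}\le C\lambda^{\frac14}(\log\lambda)^{-\frac12}.
\end{equation}
\end{theorem}

Neither term in \eqref{main} can be improved, even if $L^4$ is replaced by $L^2$.

\begin{theorem}\label{thm2}
Let $M=(\R/2\pi\mathbb Z)^2$, and let $\gamma$ be a unit segment of the circle $y=0$. For each metric below, $\gamma\in\it\Pi_0$.
\begin{enumerate}
\item[(i)] If $g=dx^2+dy^2$, then $\|\chi_{[\lambda,\lambda+\delta]}\|_{L^2(M)\to L^2(\gamma)}\ge c(\lambda\delta)^{1/4}$ for $\lambda\in\mathbb N$ and $0\le\delta\le1$.
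\item[(ii)] If $g=(2-\cos y)(dx^2+dy^2)$, there is a sequence of eigenfunctions with $\lambda\to\infty$ and $|e_\lambda|\ge c\lambda^{1/4}(\log\lambda)^{-1/2}$ on $\gamma$.
\end{enumerate}
\end{theorem}

Part (i) is the usual Knapp example. The eigenfunctions in (ii) are of the type studied by Colin de Verdi\`ere and Parisse \cite{cp}. The metric in (ii) has conjugate points along geodesics that miss the circle, and we do not decide whether \eqref{maineig} is optimal when there are no conjugate points at all. Any improvement there would also improve \eqref{berard}, because the bound $\|\nabla e_\lambda\|_\infty\le C\lambda\|e_\lambda\|_\infty$ implies $\|e_\lambda\|_\infty\le C\lambda^{1/4}\sup_{\gamma\in\it\Pi}\|e_\lambda\|_{L^4(\gamma)}$.

In the other critical case, $(n,p)=(3,2)$, gains were obtained for constant curvature in \cite{chensogge,blair,zhang}. Variable nonpositive curvature was left as an open problem in \cite{zhang}. The next theorem settles it.

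\begin{theorem}\label{thm3}
Let $n\ge2$ and $2\le p\le\infty$. There is $C=C(M,g,p)$ such that for $\lambda\ge2$,
\[\sup_{\gamma\in\it\Pi_0}\|e_\lambda\|_{L^p(\gamma)}\le C\lambda^{\sigma(n,p)}(\log\lambda)^{-\frac12}.\]
\end{theorem}

Section 2 contains the proof of Theorem \ref{thm1}. As in \cite{sz,chensogge,top,xz}, we lift to the universal cover and treat separately the deck transformations that move $\gamma$ nearly along itself. We make this separation with a Fourier multiplier on $\gamma$, as Marshall \cite{marshall} did on arithmetic surfaces, and we follow \cite{blair} in expressing derivatives of the phase through Jacobi fields. The two parts are then averaged over different times. For the tangential part we use a local Ehrenfest time, a notion that appears in negative curvature in, for example, \cite{djn}. If $\gamma$ nearly closes up, its linearized flow is nearly the iteration of one matrix, and a weak expansion rate is compensated by a proportionally longer time. Section 3 proves Theorem \ref{thm3}, and Section 4 proves Theorem \ref{thm2}.

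We rescale the metric so that the injectivity radius is at least $10$, and we set
\[\nu=\frac{n-1}2,\qquad \Lambda=\lambda^{\varepsilon},\qquad \theta=\Lambda^{-20}.\]
In a bound $\Lambda^C$, the exponent $C$ never depends on $\varepsilon$. A function is \emph{tame} if its derivatives of each order $k\ge0$ are $O(\Lambda^{C_k})$. Only finitely many derivatives will be used. The small number $\varepsilon>0$ is fixed last, and by \eqref{rest} we may assume that $\lambda$ is large in terms of $\varepsilon$. The constants implicit in $\lesssim$ and $\approx$ are independent of $\lambda$, $\delta$, $\gamma$ and the time $T$ below.

\section{Riemannian surfaces}
Sections 2.1--2.3 apply in every dimension. From Section 2.4 on, $(n,p)$ is one of the two critical pairs, so that $2\sigma(n,p)=\nu$.

\subsection{Some reductions}
Let $\gamma:\R\to M$ be an admissible unit speed geodesic, our segment being $\gamma([-\frac12,\frac12])$. Fix an even $\beta\in C_0^\infty((-2,2))$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. Put $b(s)=\beta(2s)$ and $Ru(s)=b(s)u(\gamma(s))$. Let $Q_1$ be the Fourier multiplier on $\R$ with symbol
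\[\beta\big(\theta^{-2}(1-\tau^2/\lambda^2)\big),\]
and let $Q_0=I-Q_1$. This symbol consists of two smooth bumps of width about $\lambda\theta^2$, so $Q_0$ and $Q_1$ are uniformly bounded on every $L^p(\R)$.

Choose an even $h\in C_0^\infty((-1,1))$ with $\hat h\ge0$, and $\hat h\ge1$ on $[-1,1]$. For $T\ge1$ let $h_T=h*(T^{-1}h(\cdot/T))$. This function is supported in $(-2T,2T)$, and it and its derivatives are $O(T^{-1})$. Define
\begin{equation}\label{ST}
S_T=2\int h_T(t)e^{i\lambda t}\,R\cos(tP)R^*\,dt=R\sum_\pm\hat h(\lambda\pm P)\,\hat h(T(\lambda\pm P))\,R^*.
\end{equation}
The function of $P$ here is nonnegative, and at least $1$ on $[\lambda,\lambda+T^{-1}]$. By $TT^*$,
\begin{equation}\label{TT}
\|Q_jR\chi_{[\lambda,\lambda+\delta]}\|_{2\to p}^2\le\|Q_jS_TQ_j\|_{p'\to p},\qquad 1\le T\le\delta^{-1},\quad j=0,1.
\end{equation}
We are free to use different values of $T$ for $j=0$ and $j=1$.

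Let $S_T^{loc}$ be obtained by inserting $\beta(t/3)$ in the integral in \eqref{ST}. Its spectral multiplier is $O(T^{-1}(1+|\lambda-\mu|)^{-N})$ at $\mu\ge0$, for every $N$. Summing \eqref{rest} over unit bands gives
\begin{equation}\label{loc}
\|S_T^{loc}\|_{p'\to p}\lesssim T^{-1}\lambda^{2\sigma(n,p)}.
\end{equation}

\begin{lemma}\label{nonstat}
Let $a$ be tame and supported in $[-1,1]$. Let $\varphi$ be real and tame on $\operatorname{supp}a$, with $|\varphi'|\le1$. Suppose that either $j=1$ and $1-\varphi'^2\ge4\theta^2$ on $\operatorname{supp}a$, or $j=0$ and $1-\varphi'^2\le\theta^2/2$ there. Then $\|Q_j(ae^{i\lambda\varphi})\|_p\le\Lambda^{C_N}\lambda^{-N}$ for all $N$ and $2\le p\le\infty$.
\end{lemma}
\begin{proof}
On the support of the symbol of $Q_j$ we have $|\tau-\lambda\varphi'|\gtrsim\theta^2(\lambda+|\tau|)$. Integrate by parts in the Fourier transform of $ae^{i\lambda\varphi}$ and apply the Hausdorff--Young inequality.
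\end{proof}

\subsection{Jacobi fields}
Let $\Phi^t$ be the geodesic flow on the unit tangent bundle $SM$, which carries the Sasaki metric. Along the geodesic of $\zeta\in SM$, write the normal Jacobi equation in a parallel orthonormal frame as $Y''+\mathcal K_\zeta Y=0$. Denote its fundamental matrix by
\[A_\zeta(t)=\begin{pmatrix}X&J\\X'&J'\end{pmatrix},\qquad A_\zeta(0)=I,\]
and put $\Theta_\zeta(t)=|\det J(t)|$. The matrix $A_\zeta(t)$ is symplectic, so for some $\kappa=\kappa(M,g)\ge1$,
\[1\le\|D\Phi^t(\zeta)\|=\|A_\zeta(t)\|=\|A_\zeta(t)^{-1}\|\le e^{\kappa|t|}.\]
Reversing a segment replaces $J$ by its transpose $J^*$. The following facts are known \cite{eberlein,bon}.

\begin{lemma}\label{jacobi}
Suppose that the geodesic of $\zeta$ has no conjugate points, and let $U=J^{-1}X$. Then $U'=-J^{-1}(J^{-1})^*$, and for $|t|\ge1$,
\[\|J'J^{-1}\|+\|U\|+\|J^{-1}\|\lesssim1,\qquad\|A_\zeta\|\lesssim\Theta_\zeta.\]
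Also $\int_1^\infty\|J^{-1}\|^2dt\lesssim1$. Among segments of this geodesic of length at least $1$, moving an endpoint a bounded distance changes $\Theta$ and $\|J^{-1}\|$ by bounded factors.
\end{lemma}
\begin{proof}
The symmetric matrix $J'J^{-1}$ solves $W'+W^2+\mathcal K_\zeta=0$ on each open half-line. Riccati comparison therefore bounds it for $|t|\ge1$. Up to sign, $U(t)$ is the same matrix for the reversed segment, so it is bounded too. The bound for $J'J^{-1}$, used at either end, gives the last assertion.

The Wronskian identity reads $X'=J'J^{-1}X-(J^{-1})^*$, and it yields the formula for $U'$. Integrating the trace of that formula bounds $\int_{|t|\ge1}\|J^{-1}\|^2$. By the last assertion, $J^{-1}$ is then bounded pointwise. Thus all singular values of $J$ are bounded below, and $\|J\|\lesssim\Theta_\zeta$. Finally, $X=JU$, $J'$ and $X'$ are all $O(\|J\|)$.
\end{proof}

Let $\xi=\dot\gamma(0)$. Write $A=A_\xi$, $\Theta=\Theta_\xi$ and $m(t)=\max_{|t'|\le t}\|A(t')\|$. We say that $T$ is \emph{good} if
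\[1\le T\le(\log\lambda)^2\quad\text{and}\quad m(40T)\le\Lambda.\]

\begin{lemma}\label{shadow}
Let $T$ be good and $\eta=\dist(\zeta,\xi)\le\Lambda^{-6}$. For a suitable frame at $\zeta$ and all $|t|\le40T$,
\[\dist(\Phi^t\zeta,\Phi^t\xi)\le2\Lambda\eta,\qquad\|A_\zeta(t)-A(t)\|\le\Lambda^5\eta.\]
The same holds on the universal cover.
\end{lemma}
\begin{proof}
Join $\xi$ to $\zeta$ by a unit speed path $\zeta_u$, $0\le u\le\eta$, and choose frames along it with bounded derivative. Suppose that $\|A_{\zeta_u}(t)\|\le2\Lambda$ for $u\le u_0$ and $|t|\le40T$. Then $|\partial_u\Phi^t\zeta_u|\le2\Lambda$, and the parallel frames have covariant $u$-derivative $O(T\Lambda)$. Hence $\mathcal K_{\zeta_u}-\mathcal K_\xi=O(T\Lambda\eta)$. Since $\|A(t)A(t')^{-1}\|\le\Lambda^2$, Duhamel's formula gives
\[\|A_{\zeta_u}(t)-A(t)\|\le CT^2\Lambda^4\eta\le\Lambda^5\eta<1.\]
This strictly improves the supposition, which by continuity holds with $u_0=\eta$.
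\end{proof}

\subsection{A parametrix for long times}
Let $\tilde M$ be the universal cover, with distance $d$ and deck group $\Gamma$, and let $\tg$ be a lift of $\gamma$. No point is conjugate to $\tg(s)$. By the proof of the Cartan--Hadamard theorem, $\exp_{\tg(s)}$ is a diffeomorphism onto $\tilde M$. For $z\ne\tg(s)$ write $z=\exp_{\tg(s)}(r\omega)$, where $r=d(\tg(s),z)$. Let $v$ be the component of $\dot\tg(s)$ orthogonal to $\omega$, so that
\[|v|^2=1-(\partial_sr)^2.\]

For $\alpha\in\Gamma\setminus\{\Id\}$ and $|s|,|s'|\le1$, put
\[\phi_\alpha(s,s')=d(\tg(s),\alpha\tg(s'))\ge18.\]
We define $\omega$ and $v$ by taking $z=\alpha\tg(s')$, and we let $\omega'$ and $v'$ be the corresponding vectors at the other endpoint. Thus $|v'|^2=1-(\partial_{s'}\phi_\alpha)^2$. Put $\Theta_\alpha(s,s')=\Theta_\omega(\phi_\alpha)$.

\begin{proposition}\label{param}
Let $2\le p\le\infty$, and assume one of the following:
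\[\text{\rm(A)}\quad 1\le T\le\log\Lambda\text{ and }Q=I;\qquad\quad\text{\rm(B)}\quad T\text{ is good and }Q=Q_1.\]
Then
\[S_TQ=\big(S_T^{loc}+T^{-1}\lambda^\nu(K^++K^-)\big)Q+O_{p'\to p}(\Lambda^C\lambda^{\nu-\frac12}),\]
where
\begin{equation}\label{K}
K^\pm f(s')=\sum_{\alpha\ne\Id}\int e^{\pm i\lambda\phi_\alpha(s,s')}a_\alpha^\pm(s,s')f(s)\,ds,\qquad|a_\alpha^\pm|\lesssim\Theta_\alpha^{-\frac12}.
\end{equation}
At most $\Lambda^C$ terms are nonzero. The amplitudes are tame. On their supports $\phi_\alpha$ is tame, $|s|,|s'|<1$ and $\phi_\alpha\le2T$, and in case {\rm(B)} also $|v|\le3\theta$.
\end{proposition}

\begin{proof}
In case (A) let $\psi=1$ and $\Omega=\{(s,z):|s|\le1,\ r\le6T\}$. In case (B) let
\[\psi(s,z)=\beta(r/2)+(1-\beta(r/2))\,\beta\big(|v|^2/4\theta^2\big),\]
and add to the definition of $\Omega$ the condition that $r\le4$ or $|v|\le3\theta$.

\emph{Step 1: bounds on $\Omega$.} Each point of $M$ has at most $\Lambda^C$ lifts $z$ that occur in $\Omega$. In case (A) this follows from volume comparison. In case (B), Lemma \ref{shadow} places these lifts within distance $5$ of $\tg([-7T,7T])$, so there are $O(T)$ of them.

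For $(s,z)\in\Omega$, the linearized flow between any two points of the segment from $\tg(s)$ to $z$ is $O(\Lambda^C)$. In case (A) this is clear, and in case (B) it follows from Lemma \ref{shadow}. Each higher derivative of the flow solves the linearized equation with a source that is polynomial in the lower derivatives. By Duhamel's formula and induction, the $k$th derivative is $O(\Lambda^{C_k})$. So the map $(s,w)\mapsto(s,\exp_{\tg(s)}w)$ has tame derivatives on the preimage of $\Omega$. By Lemma \ref{jacobi} the inverse of its differential is $O(\Lambda^C)$, and hence the inverse map is tame. Consequently $r^2$, $\psi$, and the metric and inverse metric in normal coordinates at $\tg(s)$ are tame on $\Omega$.

\emph{Step 2: the Hadamard parametrix.} We recall its form \cite[Section 2.4]{hangzhou}. For a large fixed $N=N(n)$,
\[H(t,s,z)=\sum_{j=0}^Nw_j(s,z)E_j(t,r),\qquad E_j(t,r)=c_j|t|\,\chi_+^{j-\nu-1}(t^2-r^2),\]
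where $\chi_+^a$ is the usual homogeneous distribution of degree $a$ supported in $[0,\infty)$. The Cauchy data of $H$ are $(\delta_{\tg(s)},0)$, and
\[(\partial_t^2-\Delta_z)H=-(\Delta_zw_N)E_N.\]
Here $w_0=r^\nu\Theta_\omega(r)^{-1/2}$. The other $w_j$ are obtained recursively by applying $\Delta_z$, multiplying by $w_0^{\pm1}$, and integrating along rays from $\tg(s)$. These rays stay in $\Omega$, so all the $w_j$ are tame on $\Omega$.

Let $k\in C_0^\infty((-2T,2T))$ have uniformly bounded derivatives of each order. For $r\ge2$,
\begin{equation}\label{time}
\int k(t)e^{i\lambda t}E_j(t,r)\,dt=(\lambda/r)^{\nu-j}\sum_\pm c_j^\pm(r)e^{\pm i\lambda r}+c_j^0(r).
\end{equation}
The functions $c_j^\pm$ have uniformly bounded derivatives of each order, $c_j^0$ is tame, and all three vanish for $r\ge2T$. To see this, insert the cutoff $\beta(2(|t|-r))$ and substitute $t=\pm(r+u)$. The result is a constant times
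\[e^{\pm i\lambda r}\int e^{\pm i\lambda u}\chi_+^{j-\nu-1}(u)\,\beta(2u)\,k(\pm(r+u))\,(r+u)(2r+u)^{j-\nu-1}\,du.\]
By homogeneity, this integral and its $r$-derivatives are $O((\lambda/r)^{\nu-j})$. On the support of the complementary cutoff, $E_j$ is smooth with derivatives bounded by powers of $T$, and this part gives $c_j^0$.

\emph{Step 3: the error.} Let $f=Qf_0$ with $\|f_0\|_{p'}=1$, so that $\|bf\|_1\lesssim1$. For $|t|\le2T$ define distributions on $M$ by
\[V(t,z)=\sum_{\alpha\in\Gamma}\int(\psi H)(t,s,\alpha z)\,b(s)f(s)\,ds,\qquad Z(t)=\cos(tP)R^*f-V(t).\]
Then $Z$ has zero Cauchy data and $(\partial_t^2-\Delta)Z=G_1+G_2$. The sources are defined like $V$, with $\psi H$ replaced by $\psi(\Delta w_N)E_N$ and $[\Delta,\psi]H$ respectively. For $N$ large, $\|G_1(t)\|_{C^n}\le\Lambda^C$. In case (A), $G_2=0$. In case (B), $[\Delta,\psi]H$ is supported where $|t|\ge r\ge2$ and $|v|^2\ge4\theta^2$. The energy inequality therefore gives
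\begin{equation}\label{data}
\|Z(t)\|_{H^{n+1}}+\|\partial_tZ(t)\|_{H^n}\le\Lambda^C,\qquad|t|\le1.
\end{equation}

For $|t|\le T$ put $Z^\sharp(t)=\int h(t')e^{i\lambda t'}Z(t+t')\,dt'$, and define $G_1^\sharp$ and $G_2^\sharp$ likewise. We claim that $\|G_2^\sharp(t)\|_{C^n}\le\Lambda^C$. Apply \eqref{time} with $k=h(\cdot-t)$. The terms $c_j^0$ contribute $O(\Lambda^C)$. The other terms, and their $z$-derivatives up to order $n$, are sums of integrals
\[O(\lambda^{\nu+n+1})\int e^{\pm i\lambda r(s,z)}a(s)\,Q_1f_0(s)\,ds,\]
with $a$ tame and supported where $1-(\partial_sr)^2\ge4\theta^2$. These are negligible by Lemma \ref{nonstat}, which proves the claim.

Now $(\partial_t^2-\Delta)Z^\sharp=G_1^\sharp+G_2^\sharp$, and \eqref{data} bounds the Cauchy data of $Z^\sharp$. The constants in the energy inequality on $M$ grow only polynomially in time. With Sobolev embedding we get $\|Z^\sharp(t)\|_\infty\le\Lambda^C$ for $|t|\le T$. Hence
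\[\int h_T(t)e^{i\lambda t}Z(t)\,dt=T^{-1}\int h(t/T)e^{i\lambda t}Z^\sharp(t)\,dt=O_{L^\infty}(\Lambda^C).\]

\emph{Step 4: the main terms.} We may thus replace $\cos(tP)R^*f$ by $V(t)$ in \eqref{ST}, and set $z=\tg(s')$. In the term $\alpha=\Id$ we have $r\le2$ and $\psi=1$. Its part with the cutoff $\beta(t/3)$ has the kernel of $S_T^{loc}$ up to $O(1)$, by the short-time Hadamard parametrix. Its remaining part has $|t|\ge3$, where $H=O(\Lambda^C)$.

For $\alpha\ne\Id$, apply \eqref{time} with $k=Th_T$. The terms $c_0^\pm$ give \eqref{K}, with
\[a_\alpha^\pm=2b(s)b(s')\,\psi(s,\alpha\tg(s'))\,\Theta_\alpha^{-\frac12}\,c_0^\pm(\phi_\alpha).\]
The other terms have total kernel $O(\Lambda^C(1+\lambda^{\nu-1}))$.
\end{proof}

\subsection{The transversal part}
\begin{proposition}\label{trans}
If $(n,p)$ is critical and $1\le T\le\log\Lambda$, then
\[\|Q_0S_TQ_0\|_{p'\to p}\lesssim T^{-1}\lambda^\nu.\]
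\end{proposition}

We begin the proof for both critical pairs and complete it here for $n=2$. Use case (A) of Proposition \ref{param}. By Lemma \ref{nonstat}, applied in each variable, the operator $Q_0K^\pm Q_0$ changes negligibly if the amplitudes are multiplied by
\[\big(1-\beta(4|v|^2/\theta^2)\big)\big(1-\beta(4|v'|^2/\theta^2)\big).\]
Let $K$ be $K^+$ with these new amplitudes; the operator $K^-$ is treated in the same way. In view of \eqref{loc}, it is enough to prove
\begin{equation}\label{goal}
\|K\|_{p'\to p}\lesssim1.
\end{equation}

Write $\phi=\phi_\alpha$, and let $J$ and $U$ belong to the segment from $\tg(s)$ to $\alpha\tg(s')$. Differentiating $\alpha\tg(s')=\exp_{\tg(s)}(\phi\omega)$ and $\partial_s\phi=-\langle\dot\tg(s),\omega\rangle$ gives
\begin{equation}\label{var}
\begin{gathered}
\partial_{s'}\omega=J^{-1}v',\qquad\partial_s\omega'=(J^{-1})^*v,\\
\partial_s\partial_{s'}\phi=-\langle v,J^{-1}v'\rangle,\qquad\partial_s^2\phi=\langle Uv,v\rangle.
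\end{gathered}
\end{equation}

Divide $[-1,1]$ into equal intervals of length $\rho\approx\Lambda^{-D}$. The constant $D$ is much larger than the exponents $C$ below, which do not depend on it. A \emph{block} is a triple $(\alpha_j,I_j,I_j')$ such that the amplitude for $\alpha_j$ does not vanish identically on the product $I_j\times I_j'$ of two of these intervals. Let $K_j:L^2(I_j)\to L^2(I_j')$ be the corresponding piece of $K$, and let $\phi_j=\phi_{\alpha_j}$. A tame function varies by at most $\Lambda^C\rho$ on a block, so $|v|,|v'|\ge\theta/4$ throughout each block. The number of blocks is at most $\Lambda^C\rho^{-2}$, and we take $\varepsilon$ so small that every such expression below is at most $\lambda^{1/100}$.

Call a block \emph{degenerate} if $|\partial_s\partial_{s'}\phi_j|\le\rho^{1/2}$ throughout it. On any other block, $|\partial_s\partial_{s'}\phi_j|\ge\rho^{1/2}/2$ everywhere. The kernel of $K_jK_j^*$ is then an integral over $I_j$ with phase $\Psi(s)=\phi_j(s,s_1')-\phi_j(s,s_2')$, where
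\[|\Psi'|\ge\tfrac12\rho^{\frac12}|s_1'-s_2'|,\qquad|\Psi''|\le\Lambda^C|s_1'-s_2'|.\]
One integration by parts bounds this kernel by $\Lambda^C\rho^{-1}(1+\lambda|s_1'-s_2'|)^{-1}$. By Schur's test $\|K_j\|_{2\to2}^2\le\Lambda^C\rho^{-1}\lambda^{-1}\log\lambda$, and so
\begin{equation}\label{nondeg}
\sum_{j\ \mathrm{nondegenerate}}\|K_j\|_{2\to2}\le\lambda^{-\frac13}.
\end{equation}

If $n=2$, then $|\partial_s\partial_{s'}\phi|=|v||v'|/J\ge\Lambda^{-C}$ by \eqref{var}, and no block is degenerate. Interpolating \eqref{nondeg} with $\|K\|_{1\to\infty}\le\Lambda^C$ gives $\|K\|_{4/3\to4}\le\Lambda^C\lambda^{-1/6}\le1$. This proves Proposition \ref{trans} for surfaces.

\subsection{The tangential part}
Let $\tilde\xi=\dot\tg(0)$ and $t_\alpha=d(\tg(0),\alpha\tg(0))$. Define the set of return times
\[\mathcal R_T=\big\{t_\alpha:\ \alpha\ne\Id,\ t_\alpha\le4T,\ \dist(\Phi^{t_\alpha}\tilde\xi,\alpha\tilde\xi)\le\Lambda^{-18}\big\},\]
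and put
\[\Sigma(T)=\sum_{t\in\mathcal R_T}\Theta(t)^{-\frac12}.\]
Distinct points $\alpha\tg(0)$ are at least $20$ apart. Hence each return time comes from only one $\alpha$, and the set $\mathcal R_T\cup\{0\}$ is $19$-separated.

\begin{proposition}\label{tang}
If $(n,p)$ is critical and $T$ is good, then
\[\|Q_1S_TQ_1\|_{p'\to p}\lesssim T^{-1}\lambda^\nu(1+\Sigma(T)).\]
\end{proposition}
\begin{proof}
Use case (B) of Proposition \ref{param}. By Lemma \ref{nonstat} we may multiply the amplitudes by $\beta(|v'|^2/4\theta^2)$, so that $|v|,|v'|\le3\theta$ on their supports. It suffices to show that the resulting kernels are $O(\Sigma(T))$.

Fix $(s,s')$ in the support of the amplitude for $\alpha$. The connecting geodesic leaves in a direction within $O(\theta)$ of $\pm\dot\tg(s)$, and arrives in a direction within $O(\theta)$ of $\pm\alpha\dot\tg(s')$. Suppose that the two signs differ. Lemma \ref{shadow} then gives $\dist(-\Phi^t\xi,\xi)\lesssim\Lambda\theta$ for some $|t|\le4T$. Apply that lemma to $\zeta=-\Phi^t\xi$ at time $t/2$. We obtain $\dist(-\Phi^{t/2}\xi,\Phi^{t/2}\xi)\lesssim\Lambda^2\theta$, which is impossible.

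Suppose that both signs are positive. Lemma \ref{shadow}, applied to $\zeta=\Phi^{-s}\omega$, gives $\dist(\Phi^t\tilde\xi,\alpha\tilde\xi)\lesssim\Lambda\theta$ for $t=s+\phi_\alpha-s'$. Thus $|t-t_\alpha|\lesssim\Lambda\theta$. As $t_\alpha\le2T+2$, it follows that $t_\alpha\in\mathcal R_T$. Moreover,
\[\Theta_\alpha(s,s')\approx\Theta_\zeta(t_\alpha)\approx\Theta(t_\alpha).\]
The first comparison is the last assertion of Lemma \ref{jacobi}, and the second follows from Lemma \ref{shadow} and $\|J^{-1}\|\lesssim1$. If both signs are negative, reversing the connecting geodesic gives the same conclusions for $\alpha^{-1}$. Each return time therefore accounts for at most two terms of \eqref{K}, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
It remains to choose the time. Put $T_0=(400\kappa)^{-1}\log\Lambda$. Since $m(40T_0)\le\Lambda^{1/10}$, the time $T_0$ is good. We need two lemmas, valid for $n=2,3$, which are proved in the next subsection.

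\begin{lemma}\label{poly}
If $T$ is good, then $\Sigma(T)\lesssim T^{1/2}$.
\end{lemma}

\begin{lemma}\label{expo}
If $T$ is good, $m(40T)=\Lambda$ and $\mathcal R_{T_0}\ne\emptyset$, then $\Sigma(T)\lesssim T/\log\lambda$.
\end{lemma}

Let $(\log\lambda)^{-2}\le\delta\le1$. We claim that some good $T\le\delta^{-1}$ satisfies
\begin{equation}\label{choice}
T^{-1}(1+\Sigma(T))\lesssim\delta^{\frac12}.
\end{equation}
If $\delta^{-1}$ is good, take $T=\delta^{-1}$ and use Lemma \ref{poly}. Otherwise, by continuity, $m(40T_1)=\Lambda$ for some $T_1\in(T_0,\delta^{-1})$. If $\mathcal R_{T_0}$ is empty, take $T=T_0$. If it is not, take $T=T_1$ and use Lemma \ref{expo}. In both of these cases the left side of \eqref{choice} is $O(1/\log\lambda)$, which is $O(\delta^{1/2})$.

Now use \eqref{TT}. For $Q_1$, apply Proposition \ref{tang} with the time just chosen. For $Q_0$, apply Proposition \ref{trans} with $T=\min\{\delta^{-1},\log\Lambda\}$. We obtain
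\begin{equation}\label{crit}
\|R\chi_{[\lambda,\lambda+\delta]}\|_{2\to p}\lesssim\lambda^{\frac\nu2}\delta^{\frac14},\qquad(\log\lambda)^{-2}\le\delta\le1.
\end{equation}
A shorter window is contained in one of width $(\log\lambda)^{-2}$. For $n=2$ this proves Theorem \ref{thm1}. \qed

\subsection{Proof of Lemmas}
Both proofs use the approximate periodicity forced by a return. Let $T$ be good, and suppose that
\begin{equation}\label{period}
1\le\ell\le4T,\qquad\dist(\Phi^\ell\xi,\xi)\le\Lambda^{-16}.
\end{equation}
Apply Lemma \ref{shadow} to $\zeta=\Phi^\ell\xi$. The frame it provides differs from the frame transported along $\gamma$ by an orthogonal matrix. Let $\mathcal O$ be the block diagonal matrix with two copies of it, and put $B=\mathcal OA(\ell)$. Then $B$ is symplectic, $\|B\|=\|A(\ell)\|$, and
\[\|\mathcal OA(\tau+\ell)-A(\tau)B\|=\|(A_\zeta(\tau)-A(\tau))B\|\le\Lambda^{-10},\qquad|\tau|\le40T.\]
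When $n=2$ the Jacobi equation does not depend on the frame, and we take $\mathcal O=I$. We claim that for $k\in\mathbb Z$ with $|\tau|,|k\ell|,|\tau+k\ell|\le40T$,
\begin{equation}\label{iterate}
\|B^k\|\le2\Lambda,\qquad\|\mathcal O^kA(\tau+k\ell)-A(\tau)B^k\|\le\Lambda^{-1}.
\end{equation}
For $k>0$, telescoping bounds the second norm by $k\Lambda^{-10}\max_{0\le j<k}\|B^j\|$. Taking $\tau=0$ gives $\|B^k\|\le2\Lambda$ by induction, so the second norm is at most $\Lambda^{-8}$. For $k<0$, apply this with $\tau+k\ell$ and $-k$ in place of $\tau$ and $k$. Then multiply by $\mathcal O^k$ on the left and by $B^k$ on the right, noting that $\|B^k\|=\|B^{-k}\|$.

\begin{proof}[Proof of Lemma \ref{poly}]
If $n=3$, then $\Theta^{-1/2}\le\|J^{-1}\|$. The return times are separated, so Lemma \ref{jacobi} and the Cauchy--Schwarz inequality give the result.

Let $n=2$. List the return times as $t_1<t_2<\cdots$, put $t_0=0$, and let $\ell=t_{i+1}-t_i$ be the smallest gap. Apply Lemma \ref{shadow} at time $-t_i$ to the two vectors $\Phi^{t_{i+1}}\xi$ and $\Phi^{t_i}\xi$. It shows that $\Phi^\ell\xi$ and $\xi$ both lie within $2\Lambda^{-17}$ of $\Phi^{-t_i}\xi$. So \eqref{period} holds.

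Define $u_0=0$, $u_1=1$ and $u_{k+1}=(\operatorname{tr}B)u_k-u_{k-1}$. Since $\det B=1$,
\begin{equation}\label{cheb}
B^k=u_kB-u_{k-1}I=u_{k+1}I-u_kB^{-1}.
\end{equation}
The upper right entry $J(t)$ of $A(t)$ has the sign of $t$, and $|J(t)|\gtrsim1$ for $|t|\ge1$. Let $N=\lfloor40T/\ell\rfloor\ge10$. For $1\le k\le N$, \eqref{iterate} gives $|J(k\ell)-u_kJ(\ell)|\le\Lambda^{-1}$, and hence $u_k>0$.

If $\operatorname{tr}B\ge2$, then $u_{k+1}-u_k\ge1$ for all $k$. Otherwise $\operatorname{tr}B=u_2=2\cos\vartheta$ with $0<\vartheta<\pi/2$. In that case $u_k=\sin k\vartheta/\sin\vartheta$, and positivity forces $N\vartheta<\pi$. In both cases
\[u_{k+1}\ge u_k\ge2k/\pi\qquad\text{if }k+1\le N/2.\]

Write $t_j=\tau+k\ell$ with $0\le\tau<\ell$. By the choice of $\ell$ we have $j\le k\le N/10$. Use the second identity in \eqref{cheb}, together with \eqref{iterate} for the exponents $k$ and $-1$. This gives
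\[J(t_j)\ge u_k\big(J(\tau)+|J(\tau-\ell)|-\Lambda^{-1}\big)-\Lambda^{-1}\gtrsim k\ge j,\]
because one of $\tau$ and $\ell-\tau$ is at least $1$. Therefore $\Sigma(T)\lesssim\sum_{j\le T}j^{-1/2}\lesssim T^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{expo}]
Note that $T>T_0$. Take $\ell\in\mathcal R_{T_0}$, so that \eqref{period} holds and $\|B\|\le m(\ell)\le\Lambda^{1/100}$. Let $N=\lfloor40T/\ell\rfloor$. By \eqref{iterate}, the spectral radius $\varrho\ge1$ of $B$ satisfies $\varrho^N\le2\Lambda$. The matrix $B$ has size at most $4$, so unitary triangularization gives
\[\|B^k\|\lesssim(1+|k|)^3\|B\|^3\varrho^{|k|}.\]
Any $t\in[-4T,4T]$ can be written as $\tau+k\ell$ with $|\tau|\le\ell$ and $|k|\le N/10$. Hence \eqref{iterate} yields
\[m(4T)\le1+CT^3\Lambda^{\frac4{100}+\frac1{10}}\le\Lambda^{\frac13}.\]

Now take any $t\in\mathcal R_T$. Choose $t_*\in[-40T,40T]$ with $\|A(t_*)\|=\Lambda$, and write $t_*=\tau+kt$ with $|\tau|\le t$ and $|k|t\le40T$. Applying \eqref{iterate} with $t$ in place of $\ell$, we find
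\[\Lambda-1\le m(4T)\|A(t)\|^{|k|}\le\Lambda^{\frac13}\|A(t)\|^{40T/t}.\]
By Lemma \ref{jacobi}, $\Theta(t)\gtrsim\|A(t)\|\ge\Lambda^{t/(80T)}$. Since the return times are separated,
\[\Sigma(T)\lesssim\sum_{j\ge1}\Lambda^{-j/(160T)}\le\frac{160T}{\log\Lambda}.\qedhere\]
\end{proof}

\section{Riemannian manifolds of higher dimension}
\subsection{An orthogonality argument in dimension three}
Let $n=3$. To finish the proof of Proposition \ref{trans} we must establish \eqref{goal} for $p=2$. By \eqref{nondeg} only the degenerate blocks remain, and the indices $j,k$ now range over these. We shall bound each block by the lengths of two arcs of directions. We then show that blocks whose phases have nearly the same first two $s$-derivatives occupy disjoint arcs, while the other pairs are almost orthogonal.

Fix a parallel orthonormal frame normal to $\tg$, and carry it to $\alpha\tg$ by $\alpha$. Let $\vartheta(s,s')\in\R/2\pi\mathbb Z$ be the azimuthal angle of $\omega$ about $\dot\tg(s)$, and let $\vartheta'(s,s')$ be that of $\omega'$ about $\alpha\dot\tg(s')$. These angles have tame derivatives where $|v|,|v'|\ge\theta/8$. Let $(s_j,s_j')$ be the center of $I_j\times I_j'$. Denote by $\mu_j$ and $\mu_j'$ the lengths of the arcs $\vartheta(s_j,I_j')$ and $\vartheta'(I_j,s_j')$. Both are at most $\Lambda^C\rho\le1$.

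\begin{lemma}\label{size}
On a degenerate block, $|\partial_{s'}\vartheta|\ge\Lambda^{-C}$ and $|\partial_s\vartheta'|\ge\Lambda^{-C}$. Moreover, $\|K_j\|_{2\to2}\lesssim(\mu_j\mu_j')^{1/2}$.
\end{lemma}
\begin{proof}
Let $(m_{ab})$ be the matrix of $J^{-1}:\omega'^\perp\to\omega^\perp$ in orthonormal bases whose first vectors are $v'/|v'|$ and $v/|v|$. The second basis vectors point in the azimuthal directions, and $|v|$, $|v'|$ are the sines of the polar angles. So \eqref{var} gives
\[|m_{11}|=\frac{|\partial_s\partial_{s'}\phi|}{|v||v'|},\qquad|\partial_{s'}\vartheta|=\frac{|v'|}{|v|}|m_{21}|,\qquad|\partial_s\vartheta'|=\frac{|v|}{|v'|}|m_{12}|.\]
Degeneracy implies $|m_{11}m_{22}|\le\Lambda^C\rho^{1/2}$, whereas $|\det J^{-1}|=\Theta_\alpha^{-1}\ge\Lambda^{-C}$. Consequently
\[\Theta_\alpha^{-1}\le2|m_{12}m_{21}|=2|\partial_{s'}\vartheta|\,|\partial_s\vartheta'|.\]
Each of the last two factors is at most $\Lambda^C$, so each is also at least $\Lambda^{-C}$. By tameness they vary by at most a factor of $2$ on the block. Thus $\|K_j\|\lesssim\rho\sup\Theta_\alpha^{-1/2}\lesssim(\mu_j\mu_j')^{1/2}$.
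\end{proof}

Write $k\sim j$ if $I_k=I_j$ and
\[\big|\partial_s^a\phi_k(s_k,s_k')-\partial_s^a\phi_j(s_j,s_j')\big|\le\rho^{\frac12}\qquad\text{for }a=1,2.\]

\begin{lemma}\label{arcs}
For each $j$ we have $\sum_{k\sim j}\mu_k\le2\pi$. If $k\not\sim j$, then $\|K_jK_k^*\|_{2\to2}\le\lambda^{-2/5}$.
\end{lemma}
\begin{proof}
We show that the open arcs belonging to the blocks $k\sim j$ are disjoint. Suppose that $k_1,k_2\sim j$, and that interior points $x_i$ of $I_{k_i}'$ give the same azimuth at $\tg(s_j)$. Write
\[z_i=\alpha_{k_i}\tg(x_i)=\exp_{\tg(s_j)}(r_i\omega_i),\qquad i=1,2.\]
By the condition with $a=1$, the cosines of the polar angles of $\omega_1$ and $\omega_2$ differ by $O(\rho^{1/2})$. Their sines are at least $\theta/4$, so $|\omega_1-\omega_2|\le\Lambda^C\rho^{1/2}$.

By \eqref{var} and the condition with $a=2$, the tame function $F(\omega,r)=\langle U_\omega(r)v,v\rangle$ takes values within $O(\rho^{1/2})$ of each other at $(\omega_1,r_1)$ and $(\omega_2,r_2)$. Hence
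\[|F(\omega_1,r_1)-F(\omega_1,r_2)|\le\Lambda^C\rho^{\frac12}.\]
Lemma \ref{jacobi} gives $\partial_rF(\omega_1,r)=-|(J^{-1})^*v|^2\le-\Lambda^{-C}$ for $1\le r\le6T$. It follows that $|r_1-r_2|\le\Lambda^C\rho^{1/2}$, and so $d(z_1,z_2)\le\rho^{1/4}$.

This forces $\alpha_{k_1}=\alpha_{k_2}$ and $|x_1-x_2|\le\rho^{1/4}$. By Lemma \ref{size} and tameness, $\vartheta(s_j,\cdot)$ is strictly monotone between $x_1$ and $x_2$, with variation less than $2\pi$. Therefore $x_1=x_2$ and $k_1=k_2$. This proves the first assertion.

If $I_j\ne I_k$, then $K_jK_k^*=0$. If $I_j=I_k$ and $k\not\sim j$, the kernel of $K_jK_k^*$ is an integral over $I_j$ with phase $\Psi(s)=\phi_j(s,x_1)-\phi_k(s,x_2)$. One of $|\Psi'|$ and $|\Psi''|$ is at least $\rho^{1/2}/2$ throughout $I_j$. Integration by parts, or van der Corput's lemma, bounds the kernel by $\Lambda^C\rho^{-1}\lambda^{-1/2}\le\lambda^{-2/5}$.
\end{proof}

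\begin{proof}[Proof of Proposition \ref{trans} for $n=3$]
Let $\mathcal P_j$ and $\mathcal P_j'$ be the spectral projections of $K_j^*K_j$ and $K_jK_j^*$ onto $[\lambda^{-1/5},\infty)$. The singular value decomposition shows that
\[\|K_j-\mathcal P_j'K_j\mathcal P_j\|\le\lambda^{-\frac1{10}},\qquad\mathcal P_j=Y_jK_j\quad\text{with}\quad\|Y_j\|\le\lambda^{\frac1{10}}.\]
By Lemma \ref{arcs}, $\|\mathcal P_j\mathcal P_k\|\le\lambda^{-1/5}$ unless $k\sim j$. The squared norm of the map $f\mapsto(\mu_j^{1/2}\mathcal P_jf)_j$ is the norm of the operator matrix $((\mu_j\mu_k)^{1/2}\mathcal P_j\mathcal P_k)_{j,k}$. Schur's test with weights $\mu_k^{1/2}$ bounds it by
\[\sup_j\sum_k\mu_k\|\mathcal P_j\mathcal P_k\|\le2\pi+\lambda^{\frac1{100}-\frac15}.\]
So $\sum_j\mu_j\|\mathcal P_jf\|_2^2\lesssim\|f\|_2^2$. Exchanging $s$ with $s'$ and $\alpha$ with $\alpha^{-1}$ gives the same inequality for $\mu_j'$ and $\mathcal P_j'$. For unit vectors $f_1,f_2\in L^2$, Lemma \ref{size} and the Cauchy--Schwarz inequality now yield
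\[\sum_j|\langle K_jf_1,f_2\rangle|\lesssim\sum_j(\mu_j\mu_j')^{\frac12}\|\mathcal P_jf_1\|_2\|\mathcal P_j'f_2\|_2+\lambda^{\frac1{100}-\frac1{10}}\lesssim1.\]
Together with \eqref{nondeg}, this proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Estimate \eqref{crit} now holds for both critical pairs, and $\delta=(\log\lambda)^{-2}$ gives the theorem for them. The case $n=2$, $p<4$ follows from H\"older's inequality.

In every other case $2\sigma(n,p)>\nu$, and size estimates suffice, much as in \cite{chen}. Take $T=\log\Lambda$ in case (A) of Proposition \ref{param}. By \eqref{loc},
\[\|Re_\lambda\|_p^2\le\|S_T\|_{p'\to p}\lesssim T^{-1}\lambda^{2\sigma(n,p)}+\Lambda^C\lambda^\nu.\]
If $\varepsilon$ is small in terms of $p$, the right side is $O(\lambda^{2\sigma(n,p)}/\log\lambda)$. \qed

\section{Tori on which the bounds are attained}
\begin{proof}[Proof of Theorem \ref{thm2}]
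(i) The flat torus has no conjugate points. The function
\[f=\sum_{|k|\le\sqrt{\lambda\delta}}e^{i(\lambda x+ky)}\]
has spectrum in $[\lambda,\lambda+\delta]$. If $N\ge\sqrt{\lambda\delta}$ is the number of terms, then $|f|=N$ on $y=0$, while $\|f\|_{L^2(M)}=2\pi N^{1/2}$.

(ii) Put $W=2-\cos y$. The circle $y=0$ is a geodesic along which the curvature is $-1/2$, so it has no conjugate points. Any other unit speed geodesic meeting it has Clairaut constant $c=W\dot x$ with $|c|<1$. Then $W^2\dot y^2=W-c^2>0$ at all times. The normal component of the Killing field $\partial_x$ is thus a Jacobi field without zeros, and Sturm's separation theorem excludes conjugate points. So the circle is admissible.

For a large integer $k$, we seek an eigenfunction $e^{ikx}u(y)$ with $\lambda\in[k+1,k+2]$. The equation is
\[u''+qu=0,\qquad q=\lambda^2W-k^2.\]
On $[0,\pi]$ we have $q\approx\lambda^2y^2+\lambda$, $q'^2\lesssim\lambda^2q$ and $|q''|\le\lambda^2$. The substitution $z=\int_0^yq^{1/2}$, $w=q^{1/4}u$ gives $w_{zz}+w=\mathcal Vw$, where
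\[\mathcal V=\frac{q''}{4q^2}-\frac{5q'^2}{16q^3},\qquad\int|\mathcal V|\,dz\lesssim\int_0^\pi\lambda^2q^{-\frac32}\,dy\lesssim1.\]
Take the solution with $w(0)=1$ and $w_z(0)=0$. Write $w=\varrho\cos\vartheta$ and $w_z=-\varrho\sin\vartheta$, with $\vartheta(0)=0$. Then $|\vartheta_z-1|\le|\mathcal V|$ and $|(\log\varrho)_z|\le|\mathcal V|$. Hence $|w|\lesssim1$, and
\[\vartheta|_{y=\pi}=\int_0^\pi q^{\frac12}\,dy+O(1).\]
The $\lambda$-derivative of this integral is $\int_0^\pi\lambda Wq^{-1/2}dy\approx\log k$. By continuity, some $\lambda\in[k+1,k+2]$ makes $\vartheta|_{y=\pi}$ a multiple of $\pi$.

Since $q'(0)=q'(\pi)=0$, for this $\lambda$ we have $u'(0)=u'(\pi)=0$. So $u$ extends to an even $2\pi$-periodic solution. Finally,
\[u(0)=q(0)^{-\frac14}\approx\lambda^{-\frac14},\qquad\int_0^\pi u^2\,dy\lesssim\int_0^\pi q^{-\frac12}\,dy\approx\frac{\log\lambda}\lambda.\]
After normalization, $|e_\lambda|\gtrsim\lambda^{1/4}(\log\lambda)^{-1/2}$ on the circle $y=0$.
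\end{proof}

\end{document}
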